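\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{palatino}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cO}{\mathcal O}
\newcommand{\cG}{\mathcal G}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cX}{\mathcal X}
\newcommand{\fo}{\mathfrak o}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\res}{\operatorname{res}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\ncl}[1]{\langle\!\langle #1\rangle\!\rangle}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem*{theorem*}{Theorem}

\title{Fundamental groups of normal and of open K\"ahler spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

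\begin{abstract}\noindent
We ask whether K\"ahler and algebraic varieties still have the same fundamental groups when smoothness or compactness is given up. Using the abelianity theorem for special manifolds, we prove that the fundamental group of a normal compact K\"ahler space is that of a normal projective variety. In contrast, we exhibit a two-step nilpotent quasi-K\"ahler group which is not quasi-projective. No such example arises from a manifold which fibres over a projective base with virtually abelian fibre group.
\end{abstract}

\section{Introduction}

The fundamental groups of compact K\"ahler manifolds are known as K\"ahler groups, and those of smooth complex projective varieties as projective groups. Baues and Riesterer \cite{BR} proved that a virtually abelian K\"ahler group is projective. Recently, Jiang and Li \cite[Theorem A]{JL} found a relative form of this result:

\begin{theorem*}
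Let $f\colon X\to B$ be a surjective holomorphic map with connected fibres from a compact K\"ahler manifold to a smooth projective variety. If the fundamental group of a general fibre has virtually abelian image in $\pi_1(X)$, then $\pi_1(X)$ is projective.
\end{theorem*}

They deduce that every K\"ahler group is projective. For this they use the \emph{abelianity theorem} of the preprint \cite[Theorem 1.1]{OAI}: a compact K\"ahler manifold which is special in the sense of Campana \cite{Cam} has virtually abelian fundamental group.

These results concern spaces which are both smooth and compact. Our question is: \emph{Which of the two assumptions is needed?} It turns out that smoothness can be weakened to normality, whereas compactness cannot be dropped.

\subsection{Normal spaces}

\begin{theorem}\label{thm:normal}
Let $X_0$ be a connected normal compact K\"ahler space, or, more generally, a normal compact complex space which is bimeromorphic to a compact K\"ahler manifold. Then $\pi_1(X_0)$ is the fundamental group of a normal projective variety.
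\end{theorem}

As in the smooth case, the proof uses the abelianity theorem. The group $\pi_1(X_0)$ is obtained from the fundamental group of a resolution by killing the loops on certain compact curves. The new task is to carry these curves along to a projective model.

\subsection{Quasi-K\"ahler and quasi-projective groups}

A \emph{quasi-K\"ahler manifold} is the complement of a proper closed analytic subset in a compact K\"ahler manifold. Its fundamental group is called quasi-K\"ahler. The fundamental group of a smooth quasi-projective variety is called quasi-projective. Whether these two classes agree is recorded as an open problem in \cite[\S8]{PaSu} and \cite[\S8.2]{Suc}.

For a number field $K$ with ring of integers $\fo$, consider the torsionfree two-step nilpotent group
\[
\Gamma_K=\left\{\begin{pmatrix}1&x&z_1&z_2\\0&1&y_1&y_2\\0&0&1&0\\0&0&0&1\end{pmatrix}\;\middle|\; x,y_i,z_i\in\fo\right\}.
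\]
Recall that a CM-field is a totally imaginary quadratic extension of a totally real number field.

\begin{theorem}\label{thm:example}
The group $\Gamma_K$ is quasi-K\"ahler if and only if $K$ is totally imaginary. It is quasi-projective if and only if $K$ contains a CM-field.
\end{theorem}

\begin{corollary}\label{cor:example}
For $K=\Q[t]/(t^4+t+1)$, the group $\Gamma_K$ is quasi-K\"ahler and not quasi-projective. None of its subgroups of finite index is the fundamental group of a normal quasi-projective variety.
\end{corollary}

\subsection{Virtually abelian fibre groups}

The relative theorem, on the other hand, does extend to open manifolds, and also to orbifolds. Let $X$ be a compact K\"ahler manifold and $D=\sum D_i$ a simple normal crossing divisor. Let $\mu_i$ be a small loop around $D_i$, choose weights $m_i\in\{1,2,\dots,\infty\}$, and put
\begin{equation}\label{eq:filling}
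\Gamma=\pi_1(X\setminus D)\big/\ncl{\mu_i^{m_i}\mid m_i<\infty}.
\end{equation}
By a \emph{fibration} we mean a surjective holomorphic map $f\colon X\to B$ with connected fibres onto a smooth projective variety. Its \emph{fibre group} is the image of $\pi_1(F\setminus D)$ in $\Gamma$, for a general fibre $F$.

\begin{theorem}\label{thm:open}
If $X$ has a fibration with virtually abelian fibre group, then $\Gamma$ is quasi-projective. If moreover all weights are finite, then $\Gamma$ is projective.
\end{theorem}

For $D=\emptyset$ this is the theorem of Jiang and Li. If in addition $B$ is a point, it is that of Baues and Riesterer. By Corollary \ref{cor:example}, ``abelian'' cannot be replaced by ``two-step nilpotent'', even if $B$ is a point. Theorems \ref{thm:example} and \ref{thm:open} do not depend on the abelianity theorem.

\subsubsection{Conditional consequences}

The manifold $X\setminus D$ is called \emph{special} if, for all $p\ge1$, every rank one subsheaf of $\Omega^p_X(\log D)$ has Iitaka dimension less than $p$. The open analogue of the abelianity theorem reads:
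\begin{itemize}
\item[(N)] The fundamental group of a special quasi-K\"ahler manifold is virtually nilpotent of class at most two.
\end{itemize}
For quasi-projective varieties this is \cite[Theorem 1.1]{JL2}. That preprint is also listed under a title which announces the quasi-K\"ahler case. Since we know only its quasi-projective version, we treat (N) as a hypothesis. It is used for the following corollary alone.

\begin{corollary}\label{cor:N}
Assume {\rm(N)}. Then:
\begin{enumerate}
\item Every quasi-K\"ahler group has a finitely generated abelian normal subgroup with quasi-projective quotient.
\item A quasi-K\"ahler group which does not contain the integral Heisenberg group is quasi-projective.
\item The orbifold fundamental group of a compact K\"ahler orbifold is projective.
\end{enumerate}
\end{corollary}

\subsection{Notes}

Between \cite{BR} and \cite{JL}, projectivity was established for linear K\"ahler groups \cite{CCE,Cl} and for fundamental groups of K\"ahler threefolds \cite{CHL}. These papers deform families of tori to algebraic ones. Lemma \ref{lem:model} is a simple form of that idea, and of the deformation theorem in \cite{BR}.

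The closest earlier work is \cite{JL}. As there, and as in \cite[\S5]{BR}, we use a rational cocycle to map the given group onto a subgroup of finite index in a semi-direct product. Section \ref{sec:base} parallels a part of \cite{JL}. What we add is the treatment of the boundary divisor in sections \ref{sec:pol} and \ref{sec:affine}, and of the curves in section \ref{sec:curves}.

The removal of isotropy in section \ref{sec:constr} follows Serre's construction \cite{Se1}. For orbifold groups of quasi-projective varieties, compare \cite{ACM}. The first assertion of Lemma \ref{lem:orbifold} is known, see \cite[\S2]{JL}, where it is attributed to Hu and Wu. The problem addressed in part 3 of Corollary \ref{cor:N} is raised in \cite[\S1.2]{Eys}.

The idea of obstructing a polarisation by the action of a number field is due to Voisin \cite{Voi}. A recent variant, which uses Poincar\'e bundles, is in \cite{HW}. The point of Theorem \ref{thm:example} is that, for an open manifold, the fundamental group alone can record this action.

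\subsection{Structure of the paper}

Theorem \ref{thm:example} is proved in section \ref{sec:example}. Sections \ref{sec:constr} and \ref{sec:pol} supply the algebraic varieties and the polarisations which are needed for the positive results. Theorem \ref{thm:open} follows in section \ref{sec:affine}. Section \ref{sec:normal} contains a relative version of Theorem \ref{thm:normal}. In section \ref{sec:red} we deduce Theorem \ref{thm:normal} and Corollary \ref{cor:N}.

\section{Induced Hodge structures on the groups $\Gamma_K$}\label{sec:example}

In this section we realise $\Gamma_K$ by a bundle over a complex torus. We then show that every realisation puts a $K$-invariant complex structure on $K\otimes\R$.

\paragraph{Conventions}
Manifolds and varieties are connected. Homology and cohomology have rational coefficients unless others are indicated. A quasi-K\"ahler manifold comes with a bimeromorphic class of K\"ahler compactifications, and maps are required to extend meromorphically.

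We use mixed Hodge theory \cite{Del}, which also applies to quasi-K\"ahler manifolds \cite{Fuj,PeSt}. Pull-backs, cup products and proper push-forwards are morphisms of mixed Hodge structures, up to Tate twist. Logarithmic $p$-forms are closed and map isomorphically onto $F^pH^p$. \emph{Polarisable} always means polarisable over $\Q$. The cohomology of an algebraic variety is graded polarisable, so its pure subquotients are polarisable. Hodge classes lift along any surjection of Hodge structures with polarisable source.

We also need a standard topological fact. If $r\colon X\to Y$ is a proper surjective holomorphic map of connected complex spaces with connected fibres, then
\begin{equation}\label{eq:fibres}
\pi_1(Y)=\pi_1(X)\big/\ncl{\pi_1(r^{-1}(y))\mid y\in Y}.
\end{equation}
Indeed, a covering of $X$ which is trivial on all fibres descends to $Y$.

\subsection{Bundles over complex tori}

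The group $\Gamma_K$ is a central extension of $\fo\oplus\fo^2$ by $\fo^2$, with commutator
\[
[(x,y),(x',y')]=xy'-x'y .
\]
Hence $H^1(\Gamma_K,\C)$ has the basis $x_\sigma=\sigma(x)$, $y_{i\sigma}=\sigma(y_i)$, where $i=1,2$ and $\sigma$ runs through the embeddings $K\to\C$. The kernel of the cup product $\bigwedge^2H^1(\Gamma_K,\C)\to H^2(\Gamma_K,\C)$ is spanned by the components of the commutator. It is therefore
\[
N=\bigoplus_\sigma N_\sigma,\qquad N_\sigma=\langle x_\sigma\wedge y_{1\sigma},\;x_\sigma\wedge y_{2\sigma}\rangle .
\]
The same description holds for every subgroup of finite index.

\begin{proposition}\label{prop:exist}
If $K$ is totally imaginary, then $\Gamma_K$ is quasi-K\"ahler. If $K$ contains a CM-field, then $\Gamma_K$ is quasi-projective.
\end{proposition}

\begin{proof}
Let $\Phi$ contain one embedding from each conjugate pair. Give the torus $T=(\fo^3\otimes\R)/\fo^3$ the complex coordinates $x_\sigma,y_{1\bar\sigma},y_{2\bar\sigma}$, $\sigma\in\Phi$. Then all elements of $N\subset H^2(T,\C)$ have type $(1,1)$. The class of the extension $\Gamma_K$ in $H^2(T,\fo^2)$ has its components in $N$. They are thus the Chern classes of holomorphic line bundles on $T$. The fibre product $U$ of the associated $\C^*$-bundles has fundamental group $\Gamma_K$. It is Zariski open in a fibre product of projectivised rank two bundles over $T$, which is a compact K\"ahler manifold.

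If $K$ contains a CM-field $K_0$, let $\Phi$ consist of all extensions of a CM-type of $K_0$. Then $T$ is isogenous to a product of abelian varieties with complex multiplication by $K_0$. Hence $T$ is projective and $U$ is quasi-projective.
\end{proof}

\subsection{The obstruction}

\begin{proposition}\label{prop:obstruct}
Let $Y$ be a quasi-K\"ahler manifold or a normal quasi-projective variety, and let $\pi_1(Y)$ be of finite index in $\Gamma_K$. Then $K$ is totally imaginary. If $Y$ is quasi-projective, then $K$ contains a CM-field.
\end{proposition}

\begin{proof}
Let $Y'\to Y$ be a resolution. Since $H^1(Y)$ injects into $H^1(Y')$, Deligne's bigrading has the form
\[
H^1(Y,\C)=I^{1,0}\oplus I^{0,1}\oplus I^{1,1},\qquad \overline{I^{0,1}}=I^{1,0}.
\]
It defines an action of $(\C^*)^2$. As $H^2(\pi_1(Y))$ injects into $H^2(Y)$, the space $N$ is the kernel of the cup product of $Y$. So $N$ is invariant under this action.

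An element $n\in N$ satisfies $n\wedge n=0$ if and only if it lies in one of the $N_\sigma$. The connected group $(\C^*)^2$ therefore preserves each $N_\sigma$. It then preserves the line $\C x_\sigma=\{v\mid v\wedge N_\sigma=0\}$. It also preserves $E_\sigma=\langle x_\sigma,y_{1\sigma},y_{2\sigma}\rangle$, the smallest subspace with $N_\sigma\subset\bigwedge^2E_\sigma$.

The $x_\sigma$ span the complexification of a rational subspace $L\cong\Hom(\fo,\Q)$, which is a vector space of dimension one over $K$. Since the $x_\sigma$ are homogeneous, $L$ is a mixed Hodge substructure and $K$ acts on it by endomorphisms. Its weight filtration consists of $K$-subspaces. So $L$ is either pure of weight one, or of type $(1,1)$.

Suppose that $L$ has type $(1,1)$. Then all $x_\sigma$ lie in $F^1$. Choose a homogeneous element $u\in E_\sigma\setminus\C x_\sigma$. Replacing $\sigma$ and $u$ by their conjugates if $u\in I^{0,1}$, we have $u\in F^1$. Thus $x_\sigma$ and $u$ are represented on $Y'$ by logarithmic forms $\xi$ and $\eta$. Since $x_\sigma\wedge u\in N$, the logarithmic form $\xi\wedge\eta$ has class zero, and so it vanishes. Consider the $4\times4$ matrices $a=E_{12}+E_{23}$ and $b=E_{34}$. They generate a nilpotent Lie algebra $\mathfrak g$ of class three, and the connection
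\[
d-a\,\xi-b\,\eta
\]
on $Y'$ is flat. The forms $\xi,\eta$ vanish on every compact K\"ahler manifold which maps to a fibre of $Y'\to Y$, because they are holomorphic and exact there. Local flat frames are thus locally constant along these fibres. By \eqref{eq:fibres}, the monodromy is a homomorphism $\pi_1(Y)\to\exp\mathfrak g$.

Its image in $\mathfrak g/[\mathfrak g,\mathfrak g]=\C^2$ consists of the periods of $(\xi,\eta)$. These span $\C^2$, since $x_\sigma$ and $u$ are independent. Triple commutators in $\exp\mathfrak g$ are given by a non-zero trilinear map on $\C^2$. Hence some triple commutator in $\pi_1(Y)$ is non-trivial, a contradiction.

So $L$ has weight one. The complex structure $J$ on $L\otimes\R$ commutes with $K$, and $K$ is its own centraliser in $\End_\Q(L)$. Thus $J\in K\otimes\R$, and $J^2=-1$ shows that $K$ is totally imaginary.

If $Y$ is quasi-projective, $L$ is polarisable. Let $\mathcal E\supset K$ be its algebra of Hodge endomorphisms. The centre $K_0$ of $\mathcal E$ centralises $K$, so it is a subfield of $K$. The Rosati involution restricts to a positive involution of $K_0$. Hence $K_0$ is totally real or a CM-field. Now $J$ lies in $\mathcal E\otimes\R$ and commutes with $\mathcal E$, so $J\in K_0\otimes\R$. Therefore $K_0$ is not totally real.
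\end{proof}

This proves Theorem \ref{thm:example}.

\begin{proof}[Proof of Corollary \ref{cor:example}]
The polynomial $t^4+t+1$ has no real root. It is irreducible modulo $2$, and it has an irreducible cubic factor modulo $3$. So its Galois group is $S_4$, and $K$ has no quadratic subfield. Then $K$ contains no CM-field, and the two propositions apply.
\end{proof}

\section{Construction of varieties with given fundamental group}\label{sec:constr}

\subsection{Orbifolds and contraction of curves}

Our orbifolds are locally quotients of $\C^n$ by finite subgroups of ${\rm GL}(n,\C)$, and $\pi_1$ denotes their orbifold fundamental group. A \emph{nodal curve} is projective, but possibly reducible or disconnected. If a nodal curve $Z$ maps to a space or an orbifold, $\ncl Z$ is the normal subgroup generated by the fundamental groups of the connected components of $Z$.

\begin{lemma}\label{lem:orbifold}
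Let $\cY$ be an orbifold whose underlying space is projective. Then $\pi_1(\cY)$ is projective. For every morphism $Z\to\cY$ from a nodal curve, $\pi_1(\cY)/\ncl Z$ is the fundamental group of a normal projective variety.
\end{lemma}

\begin{proof}
The bundle of lines in $(\cO\oplus T\cY)^{\oplus5}$ is an orbifold with the same fundamental group as $\cY$. Its underlying space $P$ is projective, since a power of $\cO(1)$ descends to a relatively ample line bundle. A non-trivial isotropy element of $\cY$ has at least two eigenvalues on $\cO\oplus T\cY$. So the points of $P$ with non-trivial isotropy have codimension at least five. Their complement $P^\circ$ is a smooth variety with $\pi_1(P^\circ)=\pi_1(\cY)$.

Twist the pull-back of $\cO\oplus T\cY$ to $Z$ by a sufficiently ample line bundle, and take five general sections. They define a lift $Z\to P^\circ$. It is an embedding, because the $\cO$-components already embed $Z$ into $\mathbb P^4$.

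Now cut $P$ down to dimension four by general hypersurfaces of high degree which contain $Z$. The resulting variety $Y$ lies in $P^\circ$, and it is smooth by \cite{AK}. The linear system of these hypersurfaces embeds $P^\circ\setminus Z$. By the Lefschetz theorem for general hyperplane sections of a smooth quasi-projective variety \cite[Part II, 1.2]{GM},
\[
\pi_1(Y)=\pi_1(Y\setminus Z)=\pi_1(P^\circ\setminus Z)=\pi_1(\cY).
\]
For $Z=\emptyset$ this is the first assertion.

Let $Z_1$ be a connected component of $Z$. Choose sections $s_1,\dots,s_k$ of a very ample line bundle which generate the ideal of $Z_1$ and embed $Y\setminus Z_1$. Choose a further section $s_0$ whose zeros meet $Z_1$ transversally in smooth points, and blow up these points. Then $[s_0:\dots:s_k]$ becomes a morphism. It is injective on $Y\setminus Z_1$ and on each exceptional divisor, and it is constant on the strict transform of $Z_1$. Its Stein factorisation is a normal projective variety in which just this curve is contracted. By \eqref{eq:fibres}, its fundamental group is $\pi_1(Y)/\ncl{Z_1}$. The other components of $Z$ remain in the smooth locus, and we contract them in turn.
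\end{proof}

\subsection{Meridians and fillings}

Let $U=X\setminus D$ be quasi-K\"ahler, with $D$ a simple normal crossing divisor. An \emph{arc} is a holomorphic map from the disc $\Delta$ to $X$ which sends the punctured disc $\Delta^*$ into $U$. A \emph{meridian} of $U$ is an element of $\pi_1(U)$ which is freely homotopic to the image of a positively oriented circle around $0$ under an arc. This notion does not change under modifications of $X$ along $D$.

In local coordinates, a meridian is a product $\prod\mu_i^{a_i}$ of commuting loops, where $a_i$ is the order of contact of the arc with $D_i$. Maps send meridians to meridians, and positive powers of meridians are meridians. The meridians of a finite covering $U'\to U$ are the meridians of $U$ which lie in $\pi_1(U')$.

A \emph{filling} of $U$ is a quotient of $\pi_1(U)$ by the normal closure of finitely many meridians. It is \emph{complete} if every meridian of $U$ has finite order in it. The group \eqref{eq:filling} is a filling, and it is complete if all weights are finite.

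A (complete) filling of $U$ is also a (complete) filling of every dense Zariski open subset $U^\circ$. Indeed, the kernel of $\pi_1(U^\circ)\to\pi_1(U)$ is the normal closure of finitely many meridians, and any arc can be moved into general position without changing its orders of contact.

\begin{lemma}\label{lem:filling}
A filling $\Gamma$ of a smooth quasi-projective variety $Y$ is quasi-projective. A complete filling is projective.
\end{lemma}

\begin{proof}
Choose a smooth projective compactification with simple normal crossing boundary $\sum E_i$. If one of the arcs which define $\Gamma$ meets $E_i\cap E_j$, blow up this intersection. This lowers the total order of contact of that arc and raises it for no arc. After finitely many steps, each defining meridian is trivial or conjugate to a power of the loop around a single $E_i$. Let $m_i$ be the order of that loop in $\Gamma$. Then $\Gamma$ has the form \eqref{eq:filling}.

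Let $\cY$ be the orbifold obtained by extracting an $m_i$-th root along each $E_i$ with $m_i<\infty$. If the filling is complete, $\Gamma=\pi_1(\cY)$ and Lemma \ref{lem:orbifold} applies. In general, form the variety $P^\circ$ from the proof of that lemma, and remove the preimages of the $E_i$ with $m_i=\infty$. What remains has fundamental group $\Gamma$.
\end{proof}

\subsection{Reduction of the fibre group}\label{sec:fib}

Let $f\colon X\to B$ be a fibration, and $\Gamma$ a filling of $U=X\setminus D$. We write $B^\circ$ for a dense Zariski open subset of $B$ over which $X$ and all strata of $D$ are smooth. Put
\[
X^\circ=f^{-1}(B^\circ),\qquad U^\circ=U\cap X^\circ .
\]
These are topological fibre bundles over $B^\circ$, with fibres $F$ and $F^\circ=F\cap U$. The fibre group $H$, which is the image of $\pi_1(F^\circ)$ in $\Gamma$, is finitely generated and normal.

Every meridian of $B^\circ$ has a positive power which lifts to a meridian of $U^\circ$. To see this, pull the family back along the arc, and choose a general arc through a point of the central fibre.

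\begin{lemma}\label{lem:shrink}
Let $H_0\le H$ have finite index. Then $\Gamma$ is a filling of a quasi-K\"ahler manifold $U_1\subset X_1$ which has a fibration whose fibre group is of finite index in $H_0$. The new filling is complete if the old one is. The manifold $X_1$ arises from $X$ by blow-ups and by passing to a projective bundle.
\end{lemma}

\begin{proof}
Take for $B^\circ$ an Artin neighbourhood \cite[3.3]{Art}. Then $\pi_1(B^\circ)$ is an iterated extension of finitely generated free groups. Such a group is good in the sense of Serre \cite[I.2.6]{Se2}. In particular, if it is the quotient of a group by a finite normal subgroup, then this subgroup injects into some finite quotient of that group. The preimage of $H_0$ in $\pi_1(F^\circ)$ contains a characteristic subgroup of finite index. Consequently there is a finite quotient $G$ of $\pi_1(U^\circ)$ such that the kernel of $\pi_1(F^\circ)\to G$ maps into $H_0$.

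Let $U'\to U^\circ$ be the associated covering. It has a factorisation $U'\to B'\to B^\circ$, where the first map has connected fibres and the second is finite \'etale. Choose a complex representation $R$ of $G$ whose free locus $R^\circ$ has complement of codimension at least two. Consider
\[
U_1=(U'\times R^\circ)/G\;\longrightarrow\;(B'\times R^\circ)/G .
\]
The target is smooth and quasi-projective, and the fibres are those of $U'\to B'$. The source is the complement of a subset of codimension at least two in the flat vector bundle $(U'\times R)/G$. Hence $\pi_1(U_1)=\pi_1(U^\circ)$.

Blow up $X$ so that $X\setminus U^\circ$ has simple normal crossings, and let $\mathcal R$ be the canonical extension of the flat bundle. Then $\mathbb P(\mathcal R\oplus\cO)$ compactifies $U_1$. Arcs lift to $U_1$ by general sections of $\mathcal R$, so $U_1$ and $U^\circ$ have the same meridians. The displayed map is meromorphic on this compactification, and we resolve it to obtain $X_1$ and its fibration.
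\end{proof}

\section{Variations of Hodge structure and existence of polarisations}\label{sec:pol}

We keep the notation of section \ref{sec:fib}. The first homology groups of $F^\circ$ and of $F$ form local systems $V$ and $\bar V$ on $B^\circ$. There is an exact sequence
\begin{equation}\label{eq:ext}
0\longrightarrow W\longrightarrow V\longrightarrow\bar V\longrightarrow0,
\end{equation}
where $W$ is spanned by the loops around the components of $D\cap F$. So $W$ has finite monodromy. The aim of this section is:

\begin{proposition}\label{prop:semiabelian}
There is an algebraic group scheme $\cG\to B^\circ$, an extension of an abelian scheme by a torus, whose sequence of rational first homology local systems is isomorphic to \eqref{eq:ext}.
\end{proposition}

\subsection{Polarisable models}

Let $S$ be a smooth quasi-projective variety. By a \emph{variation} on $S$ we mean a rational variation of Hodge structure of type $\{(1,0),(0,1)\}$, or of the dual type, which has an invariant lattice and a flat \emph{real} polarisation. Duals, subvariations and quotients are again variations. A K\"ahler class on $X$ makes $\bar V$ a variation. The polarisable variations are those which come from abelian schemes \cite[4.4.3]{Del}.

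\begin{lemma}\label{lem:model}
For every variation $L$ there is a polarisable variation $L'$ with the same local system, such that $L\otimes\R$ and $L'\otimes\R$ are isomorphic as real variations.
\end{lemma}

\begin{proof}
Let $\omega$ be a real polarisation. The space of flat alternating forms is defined over $\Q$, so there is a rational one, $\omega'$, close to $\omega$. Write $\omega'=\omega(a\,\cdot,\cdot)$. The endomorphism $a$ is flat, self-adjoint for $\omega$, and close to the identity. The binomial series defines $g=a^{-1/2}$, which is flat and self-adjoint as well. Thus $\omega'(g\,\cdot,g\,\cdot)=\omega$. The image of the Hodge filtration under $g$ is a holomorphic subbundle, and it defines a variation polarised by $\omega'$.
\end{proof}

We call $L'$ a \emph{model} of $L$. By the lemma, two theorems on abelian schemes \cite[4.2.6, 4.1.2]{Del} hold for all variations. The local systems are semisimple. The space $\Hom(L_1,L_2)$ of flat homomorphisms is a Hodge structure, and its inclusion into each fibre is a morphism.

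\begin{lemma}\label{lem:part}
Let $L'$ be a model of $L$, and let $I\subset\Hom(L,L')$ be a Hodge substructure with polarisable quotient $M$. Then $P=\bigcap_{\varphi\in I}\ker\varphi$ is a polarisable subvariation of $L$.
\end{lemma}

\begin{proof}
Evaluation is a morphism $L\to I^\vee\otimes L'$ of variations of Hodge structure, with kernel $P$. It induces a morphism $P\to M^\vee\otimes L'$ with polarisable target. This is injective, because $\Hom(L,L')$ contains an isomorphism of local systems.
\end{proof}

\subsection{The extension class}

Let $g\colon Y\to S$ be a proper submersion with connected fibres, where $Y$ is quasi-K\"ahler, and put $L=R^1g_*\Q$. The Leray spectral sequence degenerates, so
\[
H^1(S,L)=\ker\bigl(H^2(Y)\to H^2(Y_s)\bigr)\big/H^2(S)
\]
carries a mixed Hodge structure. It is graded polarisable if $Y$ is algebraic.

\begin{lemma}\label{lem:eval}
For two such families $g_1,g_2$, the evaluation map
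\[
\Hom(L_1,L_2)\otimes H^1(S,L_1)\longrightarrow H^1(S,L_2)
\]
is a morphism of mixed Hodge structures.
\end{lemma}

\begin{proof}
Let $\bar Y$ be a K\"ahler compactification of $Y_1\times_SY_2$, and $d$ the fibre dimension of $g_1$. A class $\xi\in H^{2d}(\bar Y)$ defines a morphism $Rg_{1*}\Q\to Rg_{2*}\Q$ by $x\mapsto p_{2*}(\xi\cup p_1^*x)$. Let $\varphi_\xi\colon L_1\to L_2$ be its effect in degree one. The resulting map $H^{2d}(\bar Y)(d)\otimes H^2(Y_1)\to H^2(Y_2)$ is a morphism of mixed Hodge structures. It respects the Leray filtrations, and $\xi$ acts on $H^1(S,L_1)$ through $\varphi_\xi$. Finally, $\xi\mapsto\varphi_\xi$ is a morphism of Hodge structures. It is onto $\Hom(L_1,L_2)$ by the K\"unneth formula and the global invariant cycle theorem \cite[4.1.1]{Del}, \cite[Chapter 4]{PeSt}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:semiabelian}]
Put $L=\bar V^\vee$. Choose a finite \'etale Galois covering $S\to B^\circ$, with group $G$, over which the monodromy fixes each component of $D\cap F$. The class of the sequence dual to \eqref{eq:ext} is a $G$-equivariant map
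\[
\nu\colon W^\vee\longrightarrow H^1(S,L).
\]
By the residue sequence, an element $w\in W^\vee$ is a rational combination of the components of the pull-back of $D$, with class zero in $H^2(F)$. Up to sign, $\nu(w)$ is represented by the class of this divisor in the total space. So $\nu(w)$ is a Hodge class.

Let $L'$ be a model of $L$ on $B^\circ$, and put
\[
I=\{\varphi\in\Hom_{B^\circ}(L,L')\mid\varphi\circ\nu=0\}.
\]
By Lemma \ref{lem:eval}, $I$ is the kernel of a morphism to a sum of copies of $H^1(S,L')(1)$, which is graded polarisable. So Lemma \ref{lem:part} yields a polarisable subvariation $P\subset L$. A basis of $I$ gives an exact sequence $0\to P\to L\to (L')^k$ of semisimple local systems. It remains exact on applying $H^1(S,\cdot)$. Therefore $\nu$ takes values in $H^1(S,P)$. By Lemma \ref{lem:eval} this is a mixed Hodge substructure of $H^1(S,L)$, so the values are Hodge classes of $H^1(S,P)$.

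Let $P'$ be a model of $L/P$. Choose an abelian scheme $a\colon A\to B^\circ$ with $R^1a_*\Q=P\oplus P'$. Its local system is isomorphic to $L$, and $\nu$ now takes values in the Hodge classes of $H^1(S,R^1a_*\Q)$. Using the zero section, such a class lifts to a Hodge class in $H^2(A_S)$ which vanishes on the fibres. By the Lefschetz theorem on $(1,1)$-classes, applied to a projective compactification, a multiple of it is the Chern class of an algebraic line bundle. This line bundle defines a section of the dual abelian scheme $A^\vee$ over $S$.

Thus $\nu$ lifts to a map $W^\vee\to A^\vee(S)\otimes\Q$, which we make equivariant by averaging over $G$. On a sufficiently divisible invariant lattice $W^\vee_\Z$, it comes from an equivariant homomorphism $W^\vee_\Z\to A^\vee(S)$. By the Barsotti--Weil formula and Galois descent, this defines an extension $\cG$ of $A$ by the torus with character group $W_\Z^\vee$. The extension class of its cohomology is $\pm\nu$, as required.
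\end{proof}

\section{Affine actions of fundamental groups}\label{sec:affine}

We now compare $\pi_1(U^\circ)$ with $\pi_1(\cG)$. For this we need a cocycle with values in $V$ whose values on meridians are under control. Local systems on $B^\circ$ and their pull-backs are denoted by the same letter, and $d=\dim F$.

\subsection{The cocycle of a proper family}

Let $\theta\in H^{2d}(X)$ satisfy $\int_F\theta=1$. The map $\rho(x)=f_*(\theta\cup x)$ is a retraction of $\Q_{B^\circ}\to Rf_*\Q_{X^\circ}$. So, for every local system $L$ on $B^\circ$, the Leray sequence
\begin{equation}\label{eq:leray}
0\to H^1(B^\circ,L)\to H^1(X^\circ,L)\to\Hom(\bar V,L)\to0
\end{equation}
is exact and is split by $\rho$. Let $\bar s\in H^1(X^\circ,\bar V)$ be the class which maps to the identity and satisfies $\rho(\bar s)=0$. We represent it by a cocycle on $\pi_1(X^\circ)$.

\begin{lemma}\label{lem:local}
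For every meridian $\gamma$ of $X^\circ$, we have $\bar s(\gamma)\in(\gamma-1)\bar V$.
\end{lemma}

\begin{proof}
We may assume $d\geq1$. Let $\alpha$ be an arc which defines $\gamma$. Pull $X$ back along $f\circ\alpha$, and resolve the closure of the part over $\Delta^*$. After shrinking $\Delta$ we obtain a K\"ahler manifold $(\cX,\omega)$ with a map to $X$ and a proper map $t\colon\cX\to\Delta$. The central fibre $\sum n_iE_i$ is connected and has simple normal crossings, and $\alpha$ defines a section of $t$.

Let $u$ be a $\gamma$-invariant linear form on $\bar V$, and put $\eta=u(\bar s)\in H^1(t^{-1}\Delta^*)$. The residues $r_i$ of $\eta$ satisfy $\sum r_i[E_i]=0$ in $H^2(\cX)$. By Zariski's lemma, the kernel of the matrix $(E_i\cdot E_j\cdot\omega^{d-1})$ is spanned by $(n_i)$. Hence
\[
\eta=\eta_0+\lambda\,\frac{dt}{2\pi i\,t},\qquad\eta_0\in H^1(\cX),\ \lambda\in\Q .
\]
Integrate $\theta\cup\eta$ over the hypersurface $|t|=\varepsilon$. The result is zero, since $\rho(\bar s)=0$. The term $\theta\cup\eta_0$ contributes zero by Stokes' theorem, and the other term contributes $\lambda$. So $\eta$ extends to $\cX$. As $\gamma$ bounds the section, $u(\bar s(\gamma))=0$. The common kernel of all such $u$ is $(\gamma-1)\bar V$.
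\end{proof}

\subsection{The cocycle of an open family}

Here $\theta$ has to be chosen with care, and it is essential that $B$ is algebraic.

\begin{proposition}\label{prop:cocycle}
After shrinking $B^\circ$, there is a cocycle $s\colon\pi_1(U^\circ)\to V$ which restricts to the Hurewicz map on $\pi_1(F^\circ)$, and which satisfies $s(\gamma)\in(\gamma-1)V+W$ for all meridians $\gamma$ of $U^\circ$.
\end{proposition}

\begin{proof}
Let $D_i^\circ$ be the components of $D\cap X^\circ$, with Stein factorisations $D_i^\circ\to B_i\to B^\circ$. The $B_i$ are finite \'etale over $B^\circ$, hence algebraic. For $\theta\in H^{2d}(X)$, let $\beta_i(\theta)\in H^2(B_i)$ be its integral along the fibres of $D_i^\circ\to B_i$. Then
\[
H^{2d}(X)(d)\longrightarrow\Q\oplus\bigoplus_iH^2(B_i)(1),\qquad\theta\longmapsto\Bigl(\int_F\theta,\ (\beta_i(\theta))_i\Bigr)
\]
is a morphism of mixed Hodge structures. Its image is pure, hence polarisable, and it maps onto $\Q$ because $X$ is K\"ahler. So the image contains a Hodge class with first entry $1$. Let $\theta$ be any rational preimage; it need not be a Hodge class. The $\beta_i(\theta)$ are Hodge classes, so they are classes of rational divisors. Removing the images of these divisors from $B^\circ$, we achieve $\beta_i(\theta)=0$ for all $i$.

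Put $M=\bigoplus f_*\Q_{D_i^\circ}$, and let $\mathcal C$ be the cone of the Gysin map $M[-2]\to Rf_*\Q_{X^\circ}$. By the residue sequence, the restriction map $Rf_*\Q_{X^\circ}\to R(f|_{U^\circ})_*\Q$ factors through $\mathcal C$, and
\[
\tau_{\le1}\,\mathcal C\;\cong\;\tau_{\le1}R(f|_{U^\circ})_*\Q .
\]
By the projection formula, the composite of the Gysin map with $\rho$ is the element $(\beta_i(\theta))_i$ of ${\rm Ext}^2(M,\Q)=\bigoplus H^2(B_i)$. It vanishes, so $\rho$ extends to $\mathcal C$. For every local system $L$ we thus obtain an exact sequence
\[
0\to H^1(B^\circ,L)\to H^1(U^\circ,L)\to\Hom(V,L)\to0 ,
\]
with a retraction which is natural in $L$ and extends that of \eqref{eq:leray}. Let $s\in H^1(U^\circ,V)$ be the class which maps to the identity and is killed by the retraction. By naturality, its image in $H^1(U^\circ,\bar V)$ is the restriction of $\bar s$. Now apply Lemma \ref{lem:local}.
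\end{proof}

\subsection{The algebraic model}

Let $\cG$ be as in Proposition \ref{prop:semiabelian}, with abelian quotient $A$. The zero section gives $\pi_1(\cG)=\Lambda'\rtimes\pi_1(B^\circ)$, where $\Lambda'$ is an invariant lattice in $V$.

\begin{lemma}\label{lem:merG}
An element $(v,q)\in\pi_1(\cG)$ is a meridian if and only if $q$ is a meridian of $B^\circ$ and $v\in(q-1)V+W$.
\end{lemma}

\begin{proof}
Apply Lemma \ref{lem:local} to a smooth projective compactification of $A$ over $B$, with $\theta$ the class of the closure of the zero section. Then $\bar s$ is represented by $(v,q)\mapsto v\bmod W$. So the conditions are necessary.

Conversely, let them be satisfied, and pull $\cG$ back along an arc which defines $q$. Since $q$ has finite order on $W$, we can write $v=(1-q)x+w$ with $x\in V$, $w\in W$ and $qw=w$. Uniformise $\Delta^*$ by $t=e^{2\pi i\tau}$, and put $\sigma(\tau)=x+\tau w$. Then
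\[
\sigma(\tau+1)=q\,\sigma(\tau)+v .
\]
So $\sigma$ defines a holomorphic section of $\cG=\Lambda'\backslash V_\C/F^0$ over $\Delta^*$, whose loop is $(v,q)$. If $nx$ and $nw$ lie in $\Lambda'$, then $n\sigma$ is the cocharacter $t\mapsto t^{nw}$ of the torus part, which is meromorphic at $0$. Multiplication by $n$ is a finite map, so $\sigma$ is meromorphic too. Hence it is an arc.
\end{proof}

\begin{proposition}\label{prop:open}
Let $\Gamma$ be a filling of $U$, and let $H_0$ have finite index in the fibre group of a fibration. Then $\Gamma$ has a normal subgroup $C$, contained in the kernel of $H_0\to H_1(H_0,\Q)$, such that $\Gamma/C$ is quasi-projective. If the filling is complete, $\Gamma/C$ is projective.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:shrink}, we may assume that the fibre group lies in $H_0$. Take $B^\circ$ and $s$ from Proposition \ref{prop:cocycle}. Since $\pi_1(U^\circ)$ is finitely generated, we can rescale the identification of $V$ with the homology of the fibres of $\cG$ so that $s$ takes values in $\Lambda'$. This gives a homomorphism
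\[
h=(s,f_*)\colon\pi_1(U^\circ)\longrightarrow\Lambda'\rtimes\pi_1(B^\circ)=\pi_1(\cG).
\]
Its image maps onto $\pi_1(B^\circ)$ and meets $\Lambda'$ in the lattice $\Lambda=s(\pi_1(F^\circ))$. So the image has finite index, and it is the fundamental group of a finite covering $Y$ of $\cG$. This is a smooth quasi-projective variety.

The kernel of $h$ is the image of the kernel of $\pi_1(F^\circ)\to V$. Its image $C$ in $\Gamma$ therefore lies in the kernel of $H_0\to H_1(H_0,\Q)$. By Proposition \ref{prop:cocycle} and Lemma \ref{lem:merG}, $h$ maps meridians to meridians. Hence $\Gamma/C$ is a filling of $Y$, and it is quasi-projective by Lemma \ref{lem:filling}.

It remains to show that this filling is complete if $\Gamma$ is. Let $y=(v,q)$ be a meridian of $Y$. Some power $q^k$ lifts to a meridian $\gamma$ of $U^\circ$. Enlarging $k$, we may assume that $\gamma$ is trivial in $\Gamma$. Write $y^k=\lambda\,h(\gamma)$ with $\lambda\in\Lambda$. Lemma \ref{lem:merG}, applied to $y^k$ and $h(\gamma)$, shows that $\lambda\in(q^k-1)V+W$. So a positive multiple of $\lambda$ is the sum of a commutator $[h(\gamma),\lambda_1]$, $\lambda_1\in\Lambda$, and an integral combination of meridians of $F^\circ$. All these terms have finite order in the abelian image of $\Lambda$ in $\Gamma/C$. Thus $\lambda$, and with it $y$, has finite order in $\Gamma/C$.
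\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:open}]
Choose $H_0$ free abelian. Then $C$ is trivial.
\end{proof}

\section{Projective models of normal spaces}\label{sec:normal}

We prove the following relative form of Theorem \ref{thm:normal}. It does not use the abelianity theorem.

\begin{proposition}\label{prop:normal}
Let $r\colon X\to X_0$ be a surjective projective morphism with connected fibres from a compact K\"ahler manifold to a normal complex space. Suppose that $X$ has a fibration $f\colon X\to B$ whose fibre group in $\Pi=\pi_1(X)$ is virtually abelian. Then $\pi_1(X_0)$ is the fundamental group of a normal projective variety.
\end{proposition}

\subsection{The base and the lattice}\label{sec:base}

Blow-ups and projective bundles affect neither $\Pi$ nor the assumption on $r$. By Lemma \ref{lem:shrink}, we may therefore assume that the fibre group is a free abelian group $\Lambda$. We may also assume that $B\setminus B^\circ$ is a simple normal crossing divisor. Put $Q=\Pi/\Lambda$. This is a quotient of $\pi_1(B^\circ)$. Let $\hat X\to X$ be the covering with group $Q$.

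Let $O\subset B$ be a small coordinate polydisc. The group $\pi_1(O\cap B^\circ)$ is abelian and generated by meridians. These have finite order in $Q$, since suitable powers lift to meridians of $X^\circ$. So $\pi_1(f^{-1}O)$ has finite image in $Q$, and each component of the preimage of $O$ in $\hat X$ is proper over $O$. Hence there is a Stein factorisation $\hat X\to\hat B\to B$. The group $Q$ acts properly on the normal space $\hat B$, with quotient $B$, and the action is free over $B^\circ$.

Replace $\hat B$ by its functorial resolution. The ideals which are blown up are $Q$-invariant, so their pull-backs descend to $X$. After blowing up $X$ accordingly, $\hat X\to\hat B$ is again holomorphic and proper with connected fibres. The space $\hat B/Q$ is projective over $B$, hence projective. The map $\Lambda=\pi_1(\hat X)\to\pi_1(\hat B)$ is onto, and it is trivial, because $\Lambda$ is generated by loops in a fibre. Thus $\hat B$ is simply connected.

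Every variation on $B^\circ$ whose monodromy factors through $Q$ extends equivariantly to $\hat B$. Indeed, its period map takes values in a bounded convex domain, so Riemann's extension theorem and the maximum principle apply. In particular, such a variation defines a variation of Hodge structure on all of $X$.

\begin{lemma}\label{lem:lattice}
The local system $L=\Lambda\otimes\Q$ is a direct summand of the variation $\bar V$. There is a class in $H^1(X,L)$ which restricts to the inclusion on $\Lambda$.
\end{lemma}

\begin{proof}
Let $L_0$ be the space of coinvariants of $\bar V$ under the kernel of $\pi_1(B^\circ)\to Q$. The meridians of $X^\circ$ act trivially on $L_0$, and by Lemma \ref{lem:local} the image of $\bar s$ in $L_0$ vanishes on them. So it descends to a cocycle $\Pi\to L_0$. Restricting to the fibre, we see that $\bar V\to L_0$ factors through $L$. Conversely, $\bar V\to L$ factors through $L_0$, since $\Pi$ acts on $\Lambda$ through $Q$. Hence $L=L_0$, and we have found the class.

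Now $L_0$ is a sum of isotypical components of the semisimple local system $\bar V$. It is therefore cut out by a central idempotent of $\End(\bar V)$. The circle group which defines the Hodge structure acts on $\End(\bar V)\otimes\R$ by algebra automorphisms. It fixes the finitely many central idempotents, so these are Hodge classes.
\end{proof}

\subsection{Lifting of curves}\label{sec:curves}

There is a map $Z\to X$ from a nodal curve such that
\begin{equation}\label{eq:Z}
\pi_1(X_0)=\Pi/\ncl Z .
\end{equation}
In fact, finitely many loops in fibres of $r$ suffice in \eqref{eq:fibres}, since both groups are finitely presented. The fibres are projective. Lift the loops piecewise to resolutions of their components. By the Lefschetz theorem, the pieces can be moved into smooth complete intersection curves through their end points. Finally, join end points with the same image by a rational curve which is mapped to that point.

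Let $E$ be a polarisable variation of weight $-1$ whose monodromy factors through $Q$, and put $\Lie E=(E\otimes\cO)/F^0$. By Deligne's theory \cite[\S2]{Zu}, $H^1(X,E)$ is a pure Hodge structure of weight zero, and $F^0$ maps to zero in $H^1(X,\Lie E)$. Restriction to a fibre is a morphism
\[
\res\colon H^1(X,E)\longrightarrow\Hom(L,E),
\]
which is onto by Lemma \ref{lem:lattice}. Restriction to $Z$ is a morphism to the graded polarisable mixed Hodge structure $H^1(Z,E)$. Its kernel $\mathcal K(E)$ is thus a Hodge substructure of $H^1(X,E)$ with polarisable quotient.

\begin{lemma}\label{lem:curves}
There are such a variation $E$ and a class $s\in H^1(X,E)$ for which $\res(s)$ is an isomorphism of local systems and the image of $s$ in $H^1(Z,\Lie E)$ is zero.
\end{lemma}

\begin{proof}
Let $L'$ be a model of $L$. Then $I=\res\mathcal K(L')$ satisfies the assumption of Lemma \ref{lem:part}. Let $P\subset L$ be the resulting polarisable subvariation, and $P'$ a model of $L/P$.

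A basis of $\mathcal K(L')$ defines a class with coefficients in $(L')^k$, whose restriction $L\to(L')^k$ has kernel $P$. Compose it with a flat projection onto the image of $L$. This gives $s_2\in H^1(X,P')$, which vanishes on $Z$, and for which $\res(s_2)$ is the quotient map.

Next consider the surjective morphism
\[
H^1(X,P)\longrightarrow\End(P),\qquad\eta\longmapsto\res(\eta)|_P .
\]
As a local system, $P$ is contained in $L'$. So $\mathcal K(P)\subset\mathcal K(L')$, and the morphism kills $\mathcal K(P)$ by the definition of $P$. It thus factors through the polarisable Hodge structure $H^1(X,P)/\mathcal K(P)$. Lift the identity of $P$ to a Hodge class of this quotient, and then to a rational class $s_1\in H^1(X,P)$. We have $s_1\in F^0+\mathcal K(P)\otimes\C$, so its image in $H^1(Z,\Lie P)$ is zero. Now $E=P\oplus P'$ and $s=(s_1,s_2)$ have the required properties.
\end{proof}

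\begin{proof}[Proof of Proposition \ref{prop:normal}]
Take $E$ and $s$ from Lemma \ref{lem:curves}, and represent $s$ by a cocycle on $\Pi$. Let $\mathbb E$ be the total space of $\Lie E$ over $\hat B$. It is simply connected, and $\Pi$ acts on it holomorphically by
\[
\gamma\cdot(b,v)=(\gamma b,\ \gamma v+s(\gamma)).
\]
The subgroup $\Lambda$ acts by translations through a lattice in each fibre. So the action is proper and effective, and the quotient orbifold $\cY$ has fundamental group $\Pi$.

The cocycle takes values in a $Q$-invariant lattice $\Lambda'$, and it embeds $\Pi$ with finite index into $\Lambda'\rtimes Q$. Hence $\cY$ is a finite covering of a polarised family of abelian varieties, with zero section, over the orbifold $[\hat B/Q]$. The polarisation defines a relatively ample line bundle. As $\hat B/Q$ is projective, so is the underlying space of $\cY$.

Let $Z_j$ be a connected component of $Z$. The homomorphism $\pi_1(Z_j)\to\Pi$ and the affine action define a torsor under $\Lie E$ on $Z_j$. Its class is the image of $s$ in $H^1(Z_j,\Lie E)$, which is zero. A holomorphic section of the torsor is a morphism $Z_j\to\cY$ which induces the given homomorphism to $\Pi$. By \eqref{eq:Z}, we get $\pi_1(X_0)=\pi_1(\cY)/\ncl Z$, and Lemma \ref{lem:orbifold} completes the proof.
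\end{proof}

\section{The algebraic reduction}\label{sec:red}

After blowing up, every compact K\"ahler manifold $X$ has a fibration $f\colon X\to B$ such that all meromorphic functions on $X$ come from $B$. This is its algebraic reduction. For $D=\emptyset$, the next lemma is due to Campana \cite[Theorem 2.39]{Cam}.

\begin{lemma}\label{lem:special}
Let $D\subset X$ be a simple normal crossing divisor. For a very general fibre $F$ of the algebraic reduction, $F\setminus D$ is special.
\end{lemma}

\begin{proof}
For $m,p\ge1$, let $\mathcal F$ be the $m$-th tensor power of $\Omega^p_{X/B}(\log D)$, modulo torsion. The sheaf $f_*\mathcal F$ is coherent, hence algebraic. Choose a basis of its rational sections over $\C(B)$. These are meromorphic sections of $\mathcal F$. They are linearly independent at a general point of $X$, since otherwise Cramer's rule would give a relation with coefficients in $\C(X)=\C(B)$.

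For very general $F$, and all $m,p$ at once, they restrict to a basis of $H^0(F,\mathcal F|_F)$ which is independent at a general point of $F$. So the powers of a rank one subsheaf of $\Omega^p_F(\log D)$ have at most one independent section, and its Iitaka dimension is at most zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:normal}]
By Hironaka's theorems, there is a projective modification $X\to X_0$ such that $X$ is a compact K\"ahler manifold with holomorphic algebraic reduction. The fibres of $X\to X_0$ are connected, because $X_0$ is normal. By Lemma \ref{lem:special} and the abelianity theorem, the fibre group of the algebraic reduction is virtually abelian. Now apply Proposition \ref{prop:normal}.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:N}]
Let $\Gamma$ be a filling of a quasi-K\"ahler manifold. After shrinking the manifold, we may use the algebraic reduction as a fibration. By Lemma \ref{lem:special} and (N), the fibre group has a torsionfree subgroup $H_0$ of finite index which is nilpotent of class at most two. The kernel of $H_0\to H_1(H_0,\Q)$ is finitely generated and central in $H_0$. So Proposition \ref{prop:open} gives part 1. It also gives part 2, since two non-commuting elements of $H_0$ would generate a Heisenberg group.

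The fundamental group of a compact K\"ahler orbifold is a complete filling of the locus with trivial isotropy. Let $U'\to B'$ be as in the proof of Lemma \ref{lem:shrink}. Finite coverings preserve the algebraic dimension, so this map compactifies to an algebraic reduction. The fundamental group of its open fibre maps onto a subgroup of finite index in $H_0$. This map kills all meridians, since $H_0$ is torsionfree. It therefore factors through the fundamental group of the compact fibre, which is virtually abelian by the abelianity theorem. So we may choose $H_0$ free abelian, and part 3 follows from Proposition \ref{prop:open}.
\end{proof}

\end{document}
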